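\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\mdiv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\tmin}{\underline{t}}
\newcommand{\tmax}{\overline{t}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{A Liouville-type theorem for cylinders over arbitrary regular minimal cones}
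\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bC_0^n\subset\R^{n+1}$ be a minimal hypercone with an isolated singularity, and let $\bC=\bC_0\times\R^l$. We show that a stationary integral varifold lying to one side of $\bC$, with density at infinity less than twice that of $\bC$, is either $\bC$ or the product of a Hardt--Simon leaf with $\R^l$. No stability or minimizing property of $\bC_0$ is assumed. For stable hypersurfaces we allow any finite density, which answers a question of L.~Simon.
\end{abstract}

\maketitle

\section{Introduction}

A minimal hypersurface lying to one side of a minimal cone is a geometric counterpart of a positive entire solution of an elliptic equation, and one expects it to be just as rigid. We prove this rigidity for the cylinder over any minimal cone with an isolated singularity.

Let $\bC_0\subset\R^{n+1}$, $n\geq3$, be the cone over a smooth closed embedded minimal hypersurface $\Sigma\subset S^n$ other than an equator. Let $E_0$ be one of the two components of its complement, and for $l\geq0$ put $\bC=\bC_0\times\R^l$ and $E=E_0\times\R^l$. If $\bC_0$ is minimizing in $\overline{E_0}$, we write $H\subset E_0$ for its Hardt--Simon leaf, and $T_\lambda=\lambda H\times\R^l$ for $\lambda>0$. These notions are recalled in Section~\ref{sec:prelim}.

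\begin{theorem}\label{thm:main}
Let $V$ be a non-zero stationary integral $(n+l)$-varifold in $\R^{n+l+1}$ with $\spt V\subset\overline E$ and $\theta_V(\infty)<2\theta_\bC(0)$. Then either $V=[\bC]$, or $\bC_0$ is minimizing in $\overline{E_0}$ and $V=[T_\lambda]$ for some $\lambda>0$.
\end{theorem}

\begin{theorem}\label{thm:stable}
Let $M\subset\overline E$ be a non-empty, smooth, properly embedded, stable minimal hypersurface of $\R^{n+l+1}$ with $\theta_M(\infty)<\infty$. Then $\bC_0$ is minimizing in $\overline{E_0}$, and $M$ is a finite union of leaves $T_\lambda$.
\end{theorem}

The closest earlier result is that of Edelen--Sz\'ekelyhidi \cite{ES}, who proved Theorem~\ref{thm:main} when $\bC_0$ is strictly minimizing and strictly stable. Simon \cite{SimonLiouville} had treated the same cones under a smallness condition on the $\R^l$-component of the normal. He also showed, for strictly stable $\bC_0$, that a one-sided \emph{strictly} stable $M$ of finite density is a cylinder, and asked whether stability of $M$ is enough. Theorem~\ref{thm:stable} shows that it is. The case $l=0$ goes back to Hardt--Simon \cite{HS85}. See \cite{Lin,Liu} for cones which minimize on one side only, such as the cone over $S^1\times S^5$, and \cite{CC} for unstable cones.

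\begin{remark}
The sum of two leaves shows that the density bound in Theorem~\ref{thm:main} is sharp. We do not know a cone $\bC_0$ as above which is minimizing without being strictly minimizing and strictly stable, but we know of no argument excluding one, and Theorem~\ref{thm:main} makes the Liouville property independent of that question. Wang \cite{Wang} constructed a leaf on each side of \emph{any} minimizing hypercone. Our results give its uniqueness for cylinders over regular cones, but we do not settle uniqueness in general.
\end{remark}

The three-annulus argument of \cite{ES} rests on a non-concentration estimate along the axis $\{0\}\times\R^l$, whose proof uses both strictness assumptions. We argue differently, by proving a Harnack inequality for the leaf parameter $t$, defined by $t=\lambda$ on $T_\lambda$. On a minimal hypersurface, $\log t$ solves an elliptic equation with weight $\Phi^2$, where $\Phi$ is the Jacobi field generated by dilations. With this weight $H$ has dimension $d=n+2\gamma$ at infinity, where $r^\gamma$ is the rate at which $H$ approaches $\bC_0$.

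When $d\geq2$, a barrier carries almost extremal values of $t$ away from the axis, to a region where the usual Harnack inequality applies. When $d<2$ the weight may concentrate along the axis. In that case we push the extremal points \emph{towards} the axis instead, and compare them by a measure estimate (Proposition~\ref{prop:measure}). A doubling inequality for $\min t$ (Lemma~\ref{lem:doubling}) is used in both cases. Theorem~\ref{thm:stable} then follows once we show that a connected stable hypersurface cannot be asymptotic to $\bC$ with higher multiplicity.

Barriers made of leaves with a varying parameter come from \cite{Sz21,ES}. The measure estimate combines Moser's logarithmic test function \cite{Moser} with a Campanato-type iteration. The multiplicity argument uses the Bochner technique of Schoen--Yau \cite{SY} and Cao--Shen--Zhu \cite{CSZ}.

\section{Preliminaries}\label{sec:prelim}

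We write $N=n+l$, $z=(x,y)\in\R^{n+1}\times\R^l$ and $r=|x|$. Taking a product with $\R$ if necessary, we assume $l\geq1$. Balls without a specified center are centered at $0$, and $B^l$ denotes a ball in $\R^l$. Unless otherwise indicated, $c$ is a large constant depending only on $E$, which may change from line to line.

\subsection{Minimal surfaces and varifolds}

We refer to \cite{SimonGMT} for the monotonicity formula and for Allard's compactness and regularity theorems. We write $[M]$ for the multiplicity one varifold of $M$, and $\theta_V(\infty)$ for the limit of the density ratios of $V$ in $B_R$ as $R\to\infty$. We use three maximum principles for a stationary integral $N$-varifold $V$.
\begin{itemize}
\item[(M1)] If $f$ is $C^2$, $f|_{\spt V}$ has a local maximum at $p$, and $\nabla f(p)\neq0$, then the trace of $D^2f(p)$ over $\nabla f(p)^\perp$ is non-positive \cite{SW,White}.
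\item[(M2)] If $\spt V$ meets a connected smooth minimal hypersurface and lies locally to one side of it, then $\spt V$ contains that hypersurface \cite{SW}.
\item[(M3)] If $V'$ is another stationary integral $N$-varifold in the same open set and $\haus^{N-2}(\spt V\cap\spt V')=0$, then the supports are disjoint \cite{Ilmanen}.
\end{itemize}

\begin{lemma}\label{lem:blowdown}
Let $V\neq0$ be a stationary integral varifold with $\spt V\subset\overline E$ and $\theta_V(\infty)<\infty$. Then $R^{-1}V\to k[\bC]$ as $R\to\infty$, for an integer $k\geq1$. If $k=1$, then either $V=[\bC]$ or $\spt V\subset E$.
\end{lemma}

\begin{proof}
Suppose the support of a stationary integral varifold $V'$ lies in $\overline E$ and meets $\bC$. Since $l\leq N-3$, it meets $\reg\bC$ by (M3), and it contains $\bC$ by (M2). So $V'-[\bC]$ is again a stationary integral varifold. The support of a non-zero cone contains $0\in\bC$, so repeating this shows that every tangent cone of $V$ at infinity is a multiple of $[\bC]$. If $k=1$ and $\spt V$ meets $\bC$, then $V-[\bC]$ has zero density at infinity and hence vanishes.
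\end{proof}

Let $\cV$ be the class of varifolds as in Lemma~\ref{lem:blowdown} with $k=1$. It is invariant under dilations and under translations in $y$, and $\cV\cup\{0\}$ is compact. We say $\bC_0$ is \emph{minimizing in $\overline{E_0}$} if $\Per(E_0;B_1)\leq\Per(E_0\setminus D;B_1)$ for all $D\Subset B_1$.

\begin{lemma}\label{lem:minimizing}
If some $V\in\cV$ has $\spt V\subset E$, then $\bC_0$ is minimizing in $\overline{E_0}$.
\end{lemma}

\begin{proof}
Suppose not. Taking the product of a better competitor with a large ball of $\R^l$ and rescaling, we see that $\bC$ is not minimizing in $\overline E$. Let $D$ minimize $\Per(E\setminus D;B_2)$ among subsets of $E\cap B_1$. Then
\begin{equation}\label{eqn:gain}
\Per(D;E)<\haus^N(\del^*D\cap\bC).
\end{equation}
Cutting off a part of $D$ of positive measure by a hyperplane decreases $\Per(D)$. Applying this to small caps of $B_1$ shows that $\overline D$ misses $E\cap\del B_1$, for the usual open representative of $D$. So $\del D\cap E$ is a locally minimizing boundary in $E$.

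By \eqref{eqn:gain}, $E\setminus D$ has density zero at some $p\in B_1\cap\reg\bC$. The standard density estimate, obtained by removing small balls from $E\setminus D$, shows that $D$ contains a neighborhood of $p$ in $E$. Hence $\lambda\spt V$ meets $\overline D$ for small $\lambda$, and it misses $\overline D$ for large $\lambda$. For the largest $\lambda$ at which they meet, $\lambda\spt V$ misses $D$ and touches $\del D\cap E$. By (M3) and (M2) it contains a component $\Gamma$ of the regular part of $\del D\cap E$. Then $\overline\Gamma$ is a compact subset of $E$, and $[\Gamma]$ is a compactly supported stationary varifold, which is impossible.
\end{proof}

From now on, until Section~\ref{sec:stable}, we assume that $\bC_0$ is minimizing in $\overline{E_0}$.

\subsection{Cylindrical cones}

Let $\lambda_1<0$ and $\phi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta_\Sigma-|A_\Sigma|^2$. Since $\bC_0$ is stable, the exponents
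\[
\gamma^\pm=-\tfrac{n-2}2\pm\sqrt{\left(\tfrac{n-2}2\right)^2+\lambda_1}
\]
are real and negative. By \cite[Theorem 2.1]{HS85} and its one-sided version \cite[Theorem 3.1]{Liu}, there is a smooth connected properly embedded hypersurface $H\subset E_0$, minimizing in $\overline{E_0}$, with $\dist(0,H)=1$, which meets each ray in $E_0$ exactly once and transversally. Outside a compact set it is the normal graph over $\bC_0$ of a positive function
\begin{equation}\label{eqn:Psi}
\Psi=(c_1+c_2\log r)\,r^\gamma\phi_1+O(r^{\gamma-\alpha}),\qquad\gamma\in\{\gamma^-,\gamma^+\}.
\end{equation}
Here $\alpha>0$, $(c_1,c_2)\neq(0,0)$, $c_2=0$ unless $\gamma^-=\gamma^+$, and the expansion may be differentiated twice; see \cite[(1.9)]{HS85} and \cite[Lemma 4.6]{Wang20}. We put
\[
d=n+2\gamma .
\]
Thus $d\geq2$ if $\gamma=\gamma^+$, and $d<2$ if $\gamma=\gamma^-<\gamma^+$. In the second case we also put $a=2-d=\gamma^+-\gamma^-$, so that $0<a<1-\gamma$.

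Define $t:E\to(0,\infty)$ by $t=\lambda$ on $T_\lambda$. It is $1$-homogeneous, satisfies $t\leq r$, and extends continuously by zero to $\bC$. Write $\nabla^T$ for the gradient along the leaves, and set
\[
\tau=\log t,\qquad X=\frac{\nabla t}{|\nabla t|},\qquad\Phi=x\cdot X=\frac1{|\nabla\tau|},\qquad\kappa=x\cdot\nabla^T\log\Phi .
\]
Since $\Phi$ is $1$-homogeneous, $\del_X\Phi=1-\kappa$. On the end of $H$ we have $\Phi=(\Psi-r\del_r\Psi)(1+O(|\nabla\Psi|^2))$, and \eqref{eqn:Psi} gives
\begin{equation}\label{eqn:bounds}
\Phi\leq\min\{r,ct\},\qquad|\nabla^T\log\Phi|+|DX|\leq c/r,\qquad\kappa\to\gamma\ \text{ as }t/r\to0.
\end{equation}
In particular $|\kappa|+|\nabla\Phi|\leq c$. Our basic operator acts on each leaf by
\[
\cL\psi=\Phi^{-2}\mdiv_T(\Phi^2\nabla^T\psi)=\tr_TD^2\psi+2\nabla^T\log\Phi\cdot\nabla\psi .
\]
Put $\omega=|\nabla^Tr|=(1-\Phi^2/r^2)^{1/2}$. If $\psi=\psi(r,y)$ on a given leaf, then the identity $\Delta_Tr^2=2n$ gives
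\begin{equation}\label{eqn:radial}
\cL\psi=\omega^2\Big(\psi_{rr}-\frac{\psi_r}r\Big)+(n+2\kappa)\frac{\psi_r}r+\Delta_y\psi .
\end{equation}
As $t/r\to0$, the coefficients approach those of $\cL_0=\del_r^2+(d-1)r^{-1}\del_r+\Delta_y$.

If $V\in\cV$ and $\spt V$ contains $T_\lambda$, then $V-[T_\lambda]$ is stationary with zero density at infinity. Together with (M2) this gives:
\begin{equation}\label{eqn:touch}
\text{if $V\in\cV$ touches $T_\lambda$ and lies to one side of it, then $V=[T_\lambda]$.}
\end{equation}

\subsection{The leaf parameter on a minimal surface}

For a $C^2$ function $\psi$, write $[\psi]=|D^2\psi|+|\nabla\psi|^2+r^{-1}|\nabla_x\psi|$.

\begin{lemma}\label{lem:equation}
Let $V$ be stationary, and suppose $\pm(\tau-\psi)|_{\spt V}$ has a local maximum at a point of $E$ where $\Phi|\nabla\psi|\leq1/2$. Then at that point
\begin{equation}\label{eqn:viscosity}
\pm\big(\cL\psi+(1-\kappa)|\nabla^T\psi|^2\big)\geq-c\,\Phi|\nabla\psi|\,[\psi].
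\end{equation}
If $M\subset E$ is a smooth minimal hypersurface transverse to $X$, then
\begin{equation}\label{eqn:divform}
|\mdiv_M(\Phi^2\nabla^M\tau)|\leq c\,\Phi^2|\nabla^M\tau|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $w$ tangent to the leaf put $A(w,w)=w\cdot D_wX$. From $\nabla\tau=X/\Phi$ we get
\[
D^2\tau(w,w)=\frac{A(w,w)}\Phi,\quad D^2\tau(w,X)=-\frac{\del_w\Phi}{\Phi^2},\quad\Delta\tau=D^2\tau(X,X)=-\frac{1-\kappa}{\Phi^2}.
\]
So for the hyperplane $P=(X-\Phi w)^\perp$,
\begin{equation}\label{eqn:trace}
(1+\Phi^2|w|^2)\tr_PD^2\tau=-(1-\kappa)|w|^2-2w\cdot\nabla\log\Phi-\Phi A(w,w).
\end{equation}
For the first claim take $w=\nabla^T\psi/(1-\Phi\del_X\psi)$, so that $P=\nabla(\tau-\psi)^\perp$. By (M1), $\pm\tr_P(D^2\psi-D^2\tau)\geq0$. The angle between $P$ and the leaf is at most $2\Phi|\nabla\psi|$, and
\[
|w-\nabla^T\psi|\leq2\Phi|\nabla_x\psi||\nabla\psi|,\qquad|A(w,w)|\leq c\,r^{-1}|\nabla_x\psi|^2 .
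\]
Now \eqref{eqn:viscosity} follows from \eqref{eqn:trace} and \eqref{eqn:bounds}.

For the second claim let $P$ be the tangent plane of $M$. Then $\Delta_M\tau=\tr_PD^2\tau$ and $(1+\Phi^2|w|^2)\nabla^M\tau=w+\Phi|w|^2X$. In \eqref{eqn:divform} the terms $w\cdot\nabla\log\Phi$ cancel, leaving
\[
\mdiv_M(\Phi^2\nabla^M\tau)=\Phi^2\,\frac{(1-\kappa)|w|^2-\Phi A(w,w)}{1+\Phi^2|w|^2},\qquad|\nabla^M\tau|^2=\frac{|w|^2}{1+\Phi^2|w|^2}.\qedhere
\]
\end{proof}

From here through Section~\ref{sec:proof}, all varifolds $V$, $V_j$ belong to $\cV$ and have support in $E$. We define
\[
\ell(y)=\dist((0,y),\spt V),\qquad\tmin(y,R)=\min_{\spt V\cap\overline{B_R(0,y)}}t,\qquad\tmax(R)=\max_{\spt V\cap\overline{B_R}}t,
\]
and $\tmin(R)=\tmin(0,R)$. Since $R^{-1}V\to[\bC]$, we have $\tmax(R)=o(R)$.

\begin{lemma}\label{lem:far}
Suppose $p_j\in\spt V_j$ converge to a point of $\reg\bC$. Then $V_j\to\bC$ smoothly, with multiplicity one, away from the axis. A subsequence of the functions $(t/t(p_j))^{1-\gamma}$ on $\spt V_j$ converges locally uniformly to a positive solution $v$ of
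\begin{equation}\label{eqn:v}
\mdiv_\bC(r^{2\gamma}\phi_1^2\nabla v)=0\quad\text{on }\reg\bC .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:blowdown} and Allard's theorem, $V_j$ is the graph over larger and larger subsets of $\reg\bC$ of positive functions $u_j\to0$. By the Harnack inequality, after dividing by their values under $p_j$, a subsequence converges to a positive Jacobi field $u$. We have $u_j=t\Psi(x/t)$, where $x\in\bC_0$ is the base point. As $t\to0$, \eqref{eqn:Psi} shows that the $\tau$-derivative of $\log(t\Psi(x/t))$ tends to $1-\gamma$, and that its $x$-gradient tends to $\nabla\log(r^\gamma\phi_1)$. So the stated limit is a multiple of $u/(r^\gamma\phi_1)$. This is a quotient of Jacobi fields, and hence solves \eqref{eqn:v}.
\end{proof}

Applying this to rescalings of a fixed $V$, we find that for every $K>1$ and all sufficiently large $R$,
\begin{equation}\label{eqn:farharnack}
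t(p)\leq c(K)\,t(q)\quad\text{for all }p,q\in\spt V\cap B_{KR}\cap\{r\geq R/K\}.
\end{equation}

\begin{lemma}\label{lem:graph}
For each $\eta>0$ there is $\delta>0$ with the following property. Suppose $q\in\spt V$ and, for one choice of sign, $\pm(\tau-\tau(q))\leq\delta$ on $\spt V\cap B_{t(q)/\delta}(q)$. Then in $B_{r(q)/2}(q)$, $V$ is a smooth multiplicity one graph over the leaf through $q$, with scale-invariant $C^1$ norm at most $\eta$. If also $r(q)\leq t(q)/\eta$, then $|\log\ell(y(q))-\tau(q)|\leq\eta$.
\end{lemma}

\begin{proof}
Consider counterexamples with $\delta_j\to0$ and $y(q_j)=0$. If $t(q_j)/r(q_j)\to0$, scale so that $r(q_j)=1$. Then both $V_j$ and the leaves through $q_j$ converge smoothly to $\bC$ away from the axis, which is a contradiction. Otherwise scale so that $t(q_j)=1$. A subsequential limit of the $V_j$ touches $T_1$ from one side, so it equals $[T_1]$ by \eqref{eqn:touch}. The convergence is smooth by Allard's theorem, and $\ell_j(0)\to\dist(0,T_1)=1$. This is again a contradiction.
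\end{proof}

\section{Barriers}

We apply \eqref{eqn:viscosity} with three families of test functions. The first gives a doubling inequality, for every value of $d$.

\begin{lemma}\label{lem:doubling}
If $R\geq\ell(y)$, then $\tmin(y,R)\leq c\,\tmin(y,2R)$.
\end{lemma}

\begin{proof}
We may take $y=0$ and $R=1$, so that $\tmin(1)\leq1$. The coefficient $1-\kappa$ in \eqref{eqn:viscosity} need not be positive, and we first build a correction for it. Let $\chi$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
\[
G=\tfrac14r^2\chi\big(L^{-1}\log(r/t)\big).
\]
By \eqref{eqn:radial}, $\cL G=(n/2+\kappa)\chi+O(L^{-1})$. For large $L$ we have $\kappa\leq0$ wherever $\chi<1$, so we can fix $L$ with
\begin{equation}\label{eqn:G}
\cL G+1-\kappa=(1+n/2)\chi+(1-\kappa)(1-\chi)+O(L^{-1})\geq1/2 .
\end{equation}
By homogeneity, $|D^iG|\leq c\,t^{2-i}$ for $i\leq2$.

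On $B_3$ let $F=9-|z|^2$, $\psi_0=P\log F$ and $g=|\nabla\psi_0|=2P|z|/F$. For $1\leq|z|<3$ we have
\[
|D^2\psi_0|+r^{-1}|\nabla_x\psi_0|\leq c\,g^2/P,\qquad\cL\psi_0=\tr_TD^2\psi_0-4P\kappa/F ,
\]
with $c$ independent of $P$. Fix $P\geq1$ so large that $|\cL\psi_0|\leq g^2/4$ there. In the same region $|D^i(g^2)|\leq c\,g^{2+i}$ for $i\leq2$. Finally let $\psi=\psi_0+h(g^2G)$, where $h$ is smooth and bounded, with $h(s)=s$ near $0$.

Since $\psi\to-\infty$ at $\del B_3$, the function $\tau-\psi$ attains its minimum on $\spt V\cap B_3$ at some $p$. If $|p|\leq1$, then $\tau\geq\tau(p)-c$ on $\spt V\cap\overline{B_2}$ and we are done. If $|p|>1$, it is enough to show that $t\geq\eps F^P$ at $p$, for some $\eps=\eps(E)>0$.

Suppose instead that $t<\eps F^P$ at $p$, and write $o(1)$ for quantities which tend to zero with $\eps$. At $p$ the numbers $t$, $\Phi$, $tg$, $\Phi g$ are all $o(1)$. So $\psi=\psi_0+g^2G$ near $p$, and
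\[
\nabla\psi=\nabla\psi_0+o(1)g,\qquad[\psi]\leq c\,g^2,\qquad\cL(g^2G)=g^2(\cL G+o(1)).
\]
Also $|\nabla^T\psi_0|^2=g^2(1-\Phi^2/|z|^2)$. By \eqref{eqn:G},
\[
\cL\psi+(1-\kappa)|\nabla^T\psi|^2\geq(1/4-o(1))\,g^2,\qquad\Phi|\nabla\psi|\,[\psi]=o(1)\,g^2 .
\]
For small $\eps$ this contradicts \eqref{eqn:viscosity} at a local minimum.
\end{proof}

The second barrier moves almost extremal values away from the axis.

\begin{lemma}\label{lem:out}
There are $\eps_0\in(0,1/2)$ and $\vartheta\in(0,1]$, with $\vartheta=1$ if $d\geq2$, such that the following holds. Suppose $p\in\spt V$, $\rho\geq t(p)$, $0<\eps\leq\eps_0$, and $\pm(\tau-\tau(p))\leq\eps$ on $\spt V\cap B_\rho(p)$. Then there is $q\in\spt V\cap B_\rho(p)$ with
\[
|\tau(q)-\tau(p)|\leq\eps,\qquad r(q)\geq c^{-1}t(p)^{1-\vartheta}\rho^\vartheta .
\]
\end{lemma}

\begin{proof}
Assume $t(p)=1$ and $y(p)=0$. Since $|\kappa|\leq c\,\omega$, by \eqref{eqn:radial} we can fix $m>2$ so large that
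\[
\cL r^m=mr^{m-2}\big((m-2)\omega^2+n+2\kappa\big)\geq mr^{m-2}.
\]
If $d<2$, take $F(r)=r^m$ and $\vartheta=2/m$. If $d\geq2$, choose $r_1$ with $n+2\kappa\geq3/2$ on $\{t\leq2,\ r\geq r_1\}$, and take a smooth convex $F$ which equals $r^m$ on $[0,r_1]$ and is affine on $[2r_1,\infty)$. In both cases, on $\{1/2\leq t\leq2\}$,
\[
\cL F\geq F'/(2r),\qquad|F''|\leq cF'/r,\qquad rF'\leq cF .
\]
Let $L=b\rho^\vartheta$, with $b\leq1/8$ small. We may assume $r(p)<L$, since otherwise $q=p$ works. Put $Z=F'(r)/(rF(L))$. For $1/2\leq r\leq L$ we have $r^2Z\leq c$, and our choice of $\vartheta$ lets us fix $b=b(E)$ so that $Z\geq100\,l\rho^{-2}$.

Let $\psi=\eps\big(12|y|^2/\rho^2-F(r)/F(L)\big)$, and let $q$ maximize $\pm\tau-\psi$ on $\spt V\cap\{r\leq L,\ |y|\leq\rho/2\}$, which is a subset of $B_\rho(p)$. Comparison with $p$ gives $\eps\geq\pm\tau(q)\geq\psi(q)$. Hence $|\tau(q)|\leq\eps$ and $|y(q)|<\rho/2$.

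If $r(q)<L$, then \eqref{eqn:viscosity}, applied to $\pm\psi$, gives
\[
-\cL\psi\leq c|\nabla\psi|^2+c\,\Phi|\nabla\psi|\,[\psi]\quad\text{at }q .
\]
But at $q$ we have $-\cL\psi\geq\eps Z/4$, while $|\nabla\psi|^2\leq c\eps^2Z$, $\Phi|\nabla\psi|\leq c\eps$ and $[\psi]\leq c\eps Z$. This is impossible for small $\eps_0$, so $r(q)=L$.
\end{proof}

\begin{cor}\label{cor:out}
Let $K>0$ and let $R$ be large, depending on $V$ and $K$. Suppose the maximum of $\pm\tau$ on $\spt V\cap\overline{B_{2R}}$ exceeds its maximum $\tau_0$ on $\spt V\cap\overline{B_R}$ by at most $K$. Then there is $q\in\spt V\cap B_{3R}$ with
\[
\pm\tau(q)\geq\tau_0-1,\qquad r(q)\geq c(K)^{-1}t(q)^{1-\vartheta}R^\vartheta .
\]
\end{cor}

\begin{proof}
Fix an integer $J\geq K/\eps_0$, and divide $[R,2R]$ into $J$ intervals of length $\rho=R/J$. On one of them, say $[s,s+\rho]$, the maximum of $\pm\tau$ over the closed ball increases by at most $\eps_0$. Apply Lemma~\ref{lem:out} at a maximum point $p$ for $\overline{B_s}$, noting that $t(p)\leq\tmax(2R)\leq\rho$ for large $R$.
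\end{proof}

When $d<2$, small positive powers of $r$ are supersolutions, and we can use them to move extremal points towards the axis. Write $\jb z=(1+|z|^2)^{1/2}$ and $\xi=r/\jb z$. Given $\sigma\in(0,a)$, put $\sigma'=\frac12\min\{\sigma,1\}$ and $k=2-\gamma$. For $0\leq\delta\leq1$ and a large constant $B$ define
\[
W_\delta=\big(\jb z^\sigma+\delta\jb z^k\big)\big(1+\xi^{\sigma'}\big)+Br^\sigma .
\]
Then $W_0(0)=1$. With constants depending on $\sigma$ and $B$ but not on $\delta$,
\begin{gather}
\jb z^\sigma+\delta\jb z^k\leq W_\delta\leq c\,\big(\jb z^\sigma+\delta\jb z^k\big),\label{eqn:W1}\\
|\log W_\delta(z')-\log W_\delta(z)|\leq c\,\big(|z'-z|/\jb z\big)^{\sigma'}\quad\text{if }|z'-z|\leq\jb z/2 .\label{eqn:W2}
\end{gather}

\begin{lemma}\label{lem:in}
Let $d<2$, $\sigma\in(0,a)$ and $P>0$. There are constants $B$, $\xi_0>0$ depending on $E,\sigma$, and $\Lambda$ depending on $E,\sigma,P$, such that the following holds for all $R>0$ and $\delta\in[0,1]$. Suppose that on $\spt V$, the point $p$ is a local maximum of $t^{1-\gamma}/W_\delta(\cdot/R)$ or a local minimum of $t\,W_\delta(\cdot/R)^P$. Then either $r(p)\leq\Lambda t(p)$, or else
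\begin{equation}\label{eqn:alternative}
\xi\geq\xi_0\quad\text{and}\quad\delta\jb z^{k-\sigma}\geq1\qquad\text{at }z=p/R .
\end{equation}
\end{lemma}

\begin{proof}
Take $R=1$, and write $W=W_\delta$ and $\Theta=(\jb z^\sigma+\delta\jb z^k)\xi^{\sigma'}\leq W$. Since $\cL_0r^s=-s(a-s)r^{s-2}$, we have
\[
r^2\cL_0W\leq\big(-\sigma'(a-\sigma')+c\,\xi^{2-\sigma'}\big)\Theta-B\sigma(a-\sigma)r^\sigma ,
\]
with $c$ independent of $B$. Choosing first $\xi_0$ small and then $B$ large, we get $r^2\cL_0W\leq-\Theta/c$ wherever \eqref{eqn:alternative} fails. Moreover $r|\nabla W|+r^2|D^2W|\leq c\,\Theta$.

We apply \eqref{eqn:viscosity} to $\psi=\beta\log W$, with $\beta=1/(1-\gamma)$ at a maximum and $\beta=-P$ at a minimum. We have
\[
\cL\psi+(1-\kappa)|\nabla^T\psi|^2=\beta\Big(\frac{\cL W}W+\big(\beta(1-\kappa)-1\big)\frac{|\nabla^TW|^2}{W^2}\Big).
\]
As $t/r\to0$, the coefficient $\beta(1-\kappa)-1$ tends to zero in the first case and is negative in the second. Also $\cL W=\cL_0W+o(1)\Theta/r^2$ and $\Phi|\nabla\psi|\,[\psi]=o(1)\Theta/(r^2W)$. So in both cases $r^2\cL_0W\geq-o(1)\Theta$ at $p$. If \eqref{eqn:alternative} fails, this bounds $t(p)/r(p)$ from below.
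\end{proof}

\section{A measure estimate}

Throughout this section $d<2$ and $\Lambda\geq1$ is fixed. Constants may depend on $\Lambda$. Our goal is the following.

\begin{prop}\label{prop:measure}
For every $\eta>0$ there is $\eps>0$ such that the following holds. Suppose $p\in\spt V$, $r(p)\leq\Lambda t(p)$, $R\geq t(p)/\eps$, and $\pm(\tau-\tau(p))\leq\eps$ on $\spt V\cap B_{10R}(p)$. Then
\[
\big|\{y\in B^l_R(y(p)):|\log\ell(y)-\tau(p)|>\eta\}\big|\leq\eta\,|B^l_R| .
\]
\end{prop}

We first need some linear theory on $T_1=H\times\R^l$. Let $\mu_H=\Phi^2\haus^n|_H$ and $\mu=\mu_H\times dy$. Put $H_s=H\cap B_s$ and $Q_s=H_s\times B^l_s$, and write
\[
\|f\|_s^2=\mu(Q_s)^{-1}\int_{Q_s}f^2\,d\mu .
\]
Fix $s_0>2\Lambda$ so large that $H_{s_0}$ is connected and $H\setminus B_{s_0/2}$ is a small graph over $\bC_0$. There is no logarithm in \eqref{eqn:Psi}, so $\Phi^2$ is comparable to $r^{d-n}$, and $\mu_H(H_s)$ is comparable to $\int_1^sr^{d-1}dr$ for $s\geq s_0$. With $d'=\max\{d,1\}<2$ we therefore have
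\begin{equation}\label{eqn:volume}
\mu_H(H_s)\leq c\,\theta^{-d'}\mu_H(H_{\theta s})\qquad\text{for }s_0\leq\theta s\leq s .
\end{equation}
Since $d<2$, integration by parts gives $\int_{s_0}^sg^2r^{d-3}dr\leq c\,g(s_0)^2+c\int_{s_0}^s(g')^2r^{d-1}dr$. We use this along the rays of the end, together with the trace and Poincar\'e inequalities on $H_{s_0}$. If $f_0$ is the mean of $f$ over $H_{s_0}$, we obtain
\begin{equation}\label{eqn:poincare}
\int_{H_s}|f-f_0|^2d\mu_H\leq s^2\int_{H_s}\frac{|f-f_0|^2}{r^2}\,d\mu_H\leq c\,s^2\int_{H_s}|\nabla f|^2d\mu_H .
\end{equation}
In particular the product $Q_s$ satisfies a Poincar\'e inequality with constant $cs^2$.

For $d\leq0$ the measure $\mu$ is not doubling on balls far from the axis. Nevertheless, subsolutions are bounded near the axis.

\begin{lemma}\label{lem:localmax}
There is $\delta_0>0$ such that the following holds for $R\geq s_0$. Let $\mathbf a$ be a measurable matrix field with $|\mathbf a-I|\leq\delta_0$, and let $f\geq0$ be a Lipschitz function with $\mdiv(\Phi^2\mathbf a\nabla f)\geq0$ weakly in $Q_R$. Then $\sup_{Q_{s_0/2}}f\leq c\,\|f\|_R$.
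\end{lemma}

\begin{proof}
We claim that there are $\theta\leq1/4$ and $K$ such that every such subsolution in $Q_s$, with $\theta s\geq s_0$, satisfies
\begin{equation}\label{eqn:step}
\big\|(f-K\|f\|_s)_+\big\|_{\theta s}\leq\tfrac12\|f\|_s .
\end{equation}
Assume $\|f\|_s=1$. The Caccioppoli inequality gives $s\|\nabla f\|_{s/2}\leq c$. Let $h$ solve $\cL h=0$ in $Q_{s/2}$ with the boundary values of $f$. The Poincar\'e inequality in $y$, for functions vanishing on the boundary, gives $\|h\|_{s/2}\leq c$. Testing both equations with $(f-h)_+$ gives
\[
\|(f-h)_+\|_{s/2}\leq cs\,\|\nabla(f-h)_+\|_{s/2}\leq cs\,\delta_0\|\nabla f\|_{s/2}\leq c\,\delta_0 .
\]
All $y$-derivatives of $h$ solve the same equation as $h$. Repeated use of the Caccioppoli inequality, followed by the Sobolev embedding in $y$, yields
\[
\sup_{|y|<s/4}\int_{H_{s/4}}\big(h^2+s^2|\nabla h|^2\big)(\cdot,y)\,d\mu_H\leq c\,\mu_H(H_s).
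\]
Let $\bar h(y)$ be the mean of $h(\cdot,y)$ over $H_{\theta s}$. By \eqref{eqn:volume} and \eqref{eqn:poincare},
\[
|\bar h(y)|\leq K:=c/\theta\quad\text{for }|y|<s/4,\qquad\|h-\bar h\|_{\theta s}^2\leq c\,\theta^{2-d'} .
\]
Since $(f-K)_+\leq(f-h)_++|h-\bar h|$, the left side of \eqref{eqn:step} is at most $c(\theta)\delta_0+c\,\theta^{1-d'/2}$. Choosing $\theta$ and then $\delta_0$ proves the claim.

Now put $f_1=f$, $s_1=R$, and inductively $f_{j+1}=(f_j-K\|f_j\|_{s_j})_+$, $s_{j+1}=\theta s_j$. Each $f_j$ is a subsolution. By \eqref{eqn:step}, $\|f_j\|_{s_j}\leq2^{1-j}\|f\|_R$ and $f\leq f_j+2K\|f\|_R$. Stop when $s_0\leq s_j<s_0/\theta$, and apply the usual local boundedness estimate to $f_j$ on this region of bounded size.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Assume $t(p)=1$ and $y(p)=0$. We will choose $\delta$ small depending on $\eta$, and then $\eps\ll\delta$. Let $u=2\eps\mp\tau$, so that $u\geq\eps$ on $\spt V\cap B_{10R}(p)$ and $u(p)=2\eps$. Put
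\[
M'=\spt V\cap B_{5R}\cap\{u<2\delta\}.
\]
Lemma~\ref{lem:graph} applies at every point of $M'$, with an accuracy that tends to zero with $\delta$. In particular $M'$ is smooth. On $M'$ we have $|\tau|\leq2\delta$. Since $|\nabla\tau|=1/\Phi$ and $|\nabla\Phi|\leq c$, the nearest point projection $\pi:M'\to T_1$ moves points by at most $c\delta\Phi$, and $\Phi\circ\pi=(1+O(\delta))\Phi$. It preserves $y$, and by Lemma~\ref{lem:graph} it is injective and has differential close to an isometry.

For small $\delta$, \eqref{eqn:divform} gives on $M'$
\[
-\mdiv(\Phi^2\nabla\log u)\geq(1-cu)\,\Phi^2|\nabla\log u|^2\geq\tfrac12\Phi^2|\nabla\log u|^2 .
\]
Transfer $f=(\log(\delta/u))_+$ to $Q_{2R}$ by $\pi$, and extend it by zero. The result is a Lipschitz function which weakly satisfies
\[
\mdiv(\Phi^2\mathbf a\nabla f)\geq\tfrac14\Phi^2|\nabla f|^2,\qquad|\mathbf a-I|\leq\delta_0 .
\]
Testing with the square of a cutoff function gives $R\,\|\nabla f\|_R\leq c$.

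Let $Z\subset B^l_R$ be the set to be estimated, and assume $|Z|>0$. If $f(x,y)>0$ for some $x\in H_{s_0}$, then the last assertion of Lemma~\ref{lem:graph} gives $|\log\ell(y)|\leq\eta$, provided $\delta$ is small. So $f=0$ on $H_{s_0}\times Z$, and \eqref{eqn:poincare} implies $\int_{H_R\times Z}f^2d\mu\leq c\,\mu(Q_R)$. If $\bar f$ is the mean of $f$ on $Q_R$, the Poincar\'e inequality gives $\|f-\bar f\|_R\leq c$. Together these show $\bar f^2\leq cR^l/|Z|$, and hence $\|f\|_R^2\leq cR^l/|Z|$. Since $p\in Q_{s_0/2}$, Lemma~\ref{lem:localmax} now gives
\[
\log^2\frac\delta{2\eps}=f(p)^2\leq\frac{cR^l}{|Z|}.
\]
Taking $\eps$ small completes the proof.
\end{proof}

\section{Growth of entire hypersurfaces}

We continue to assume $d<2$. The operator $\cL_0$ has the positive solution $r^a$, and our first task is to show that $t^{1-\gamma}$ grows more slowly than this away from the axis.

\begin{prop}\label{prop:growth}
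There is $\sigma_1=\sigma_1(E)\in(0,a)$ such that, for every $\xi_0>0$, we have $t^{1-\gamma}\leq c(V,\xi_0)|z|^{\sigma_1}$ at all points of $\spt V$ with $r\geq\xi_0|z|$ and $|z|$ large.
\end{prop}

\begin{proof}
Let $v>0$ solve \eqref{eqn:v}. By the Harnack inequality, $v$ is comparable to $\bar v(r,y)=\int_\Sigma v\,\phi_1^2$, and $\cL_0\bar v=0$. The function $g=r^{-a}\bar v$ solves
\[
g_{rr}+(1+a)r^{-1}g_r+\Delta_yg=0 ,
\]
as do $r^{-a}$ and $g_0=1+r^2-(2+a)|y|^2/l$. On the bounded set $\{0<r\leq1,\ g_0>0\}$, the Harnack inequality at $r=1$ and the maximum principle give $g+\eps r^{-a}\geq g(1,0)g_0/c$ for every $\eps>0$. Hence $g(1,0)\leq c\,g(r,0)$ for $r\leq1$. After scaling, this says that $v(Lx,0)\leq cL^av(x,0)$ for all $L\geq1$.

Fix $a'\in(a,1-\gamma)$ with $\sigma_1:=a'(1-\vartheta)<a$, and then $L$ with $cL^a<L^{a'}$. By Lemma~\ref{lem:far} and a compactness argument, whenever $q\in\spt V$ and $t(q)/r(q)$ is small enough, there is $q'\in\spt V$ with
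\begin{equation}\label{eqn:outstep}
y(q')=y(q),\qquad r(q')=Lr(q),\qquad t(q')^{1-\gamma}\leq L^{a'}t(q)^{1-\gamma}.
\end{equation}
Since $a'<1-\gamma$, the ratio $t/r$ decreases, so this step can be iterated.

Let $R$ be large. Lemma~\ref{lem:doubling} and Corollary~\ref{cor:out}, applied to $-\tau$, give $q_0\in\spt V\cap B_{3R}$ with $t(q_0)\leq c(V)$ and $t(q_0)/r(q_0)\leq c(V)R^{-\vartheta}$. Iterate \eqref{eqn:outstep} from $q_0$ until $r\geq R$. We reach a point $q$ with $R\leq r(q)\leq|q|\leq cR$ and
\[
t(q)^{1-\gamma}\leq t(q_0)^{1-\gamma}\Big(\frac{cR}{r(q_0)}\Big)^{a'}=t(q_0)^{1-\gamma-a'}\Big(\frac{cR\,t(q_0)}{r(q_0)}\Big)^{a'}\leq c(V)R^{\sigma_1}.
\]
The proposition now follows from \eqref{eqn:farharnack}.
\end{proof}

We now fix the constants in Lemma~\ref{lem:in}. Choose $\sigma\in(\sigma_1,a)$. By Lemma~\ref{lem:doubling} there is $P_0=P_0(E)$ such that, whenever $R\geq\ell(0)$,
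\begin{equation}\label{eqn:lower}
t(z)\geq c^{-1}\,\tmin(R)\,\jb{z/R}^{-P_0}\qquad\text{for all }z\in\spt V .
\end{equation}
Put $P=(P_0+1)/\sigma$, and let $\Lambda$ be given by Lemma~\ref{lem:in}. All these constants depend only on $E$.

\begin{lemma}\label{lem:harnack}
There is $\eps_1>0$ such that the following holds. Suppose $p\in\spt V$, $r(p)\leq\Lambda t(p)$, $\rho\geq t(p)/\eps_1$, and $\tau\leq\tau(p)+\eps_1$ on $\spt V\cap B_\rho(p)$. Then $t(p)\leq c\,\tmin(y(p),\rho)$.
\end{lemma}

\begin{proof}
Assume $y(p)=0$, and let $R=\rho/(10K)$, where $K=K(E)$ is chosen next. For small $\eps_1$ we have $p\in B_R$. By \eqref{eqn:lower} and \eqref{eqn:W1}, the function $t\,W_0(\cdot/R)^P$ is at least $\tmin(R)\jb{z/R}/c$ on $\spt V$, and it is at most $c\,\tmin(R)$ at some point. It therefore attains its minimum at some $q$, and for a suitable $K=K(E)\geq2$,
\[
|q|\leq KR/2,\qquad t(q)\leq c\,\tmin(R)\leq c\,t(p).
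\]
By Lemma~\ref{lem:in} with $\delta=0$, we have $r(q)\leq\Lambda t(q)$.

Let $\eps$ be given by Proposition~\ref{prop:measure} for $\eta=1/2$. By \eqref{eqn:W2}, there is a radius $R'=R/c$ such that $\tau\geq\tau(q)-\eps$ on $\spt V\cap B_{10R'}(q)$. For small $\eps_1$ we also have $R'\geq t(q)/\eps$. Hence $|\log\ell-\tau(q)|\leq1/2$ on at least half of the ball $B^l_{R'}(y(q))\subset B^l_{KR}$.

Decreasing $\eps_1$ again, we can apply Proposition~\ref{prop:measure} at $p$, with radius $KR$ and with $\eta<\frac12(R'/(KR))^l$. Then some $y$ satisfies both $|\log\ell(y)-\tau(q)|\leq1/2$ and $|\log\ell(y)-\tau(p)|\leq1/2$. So $t(p)\leq c\,t(q)\leq c\,\tmin(R)$, and $\tmin(R)\leq c\,\tmin(\rho)$ by Lemma~\ref{lem:doubling}.
\end{proof}

\begin{prop}\label{prop:bounded}
For all sufficiently large $R$ we have $\tmax(R)\leq c\,\tmin(R)$.
\end{prop}

\begin{proof}
Fix a large $R$ and let $\delta\in(0,1]$. Since $t\leq r$ and $k>1-\gamma$, the function $t^{1-\gamma}/W_\delta(\cdot/R)$ attains its maximum on $\spt V$ at some $p=p_\delta$. The maximum has a positive lower bound independent of $\delta$.

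If \eqref{eqn:alternative} held at $p_\delta$ along a sequence $\delta\to0$, then $|p_\delta|\to\infty$ and $r(p_\delta)\geq\xi_0|p_\delta|$. By Proposition~\ref{prop:growth} the maximum would be at most $c(V,R)|p_\delta|^{\sigma_1-\sigma}$, which tends to zero. So by Lemma~\ref{lem:in} we can fix $\delta$ with $r(p)\leq\Lambda t(p)$.

Let $s=R\jb{p/R}$. By \eqref{eqn:W2}, there is a radius $\rho=s/c$ such that $\tau\leq\tau(p)+\eps_1$ on $\spt V\cap B_\rho(p)$. If $R$ was chosen large enough, then $t(p)\leq\tmax(s)\leq\eps_1\rho$. Lemmas~\ref{lem:harnack} and \ref{lem:doubling} give
\[
t(p)\leq c\,\tmin(y(p),\rho)\leq c\,\tmin(y(p),2s)\leq c\,\tmin(R).
\]
Finally $W_\delta\geq1$ everywhere and $W_\delta\leq c$ on $\overline{B_1}$, so the choice of $p$ gives $\tmax(R)\leq c\,t(p)$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
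By Lemmas~\ref{lem:blowdown} and \ref{lem:minimizing}, we may assume that $V\in\cV$, that $\spt V\subset E$, and that $\bC_0$ is minimizing in $\overline{E_0}$. Let $\tau_+$ and $\tau_-$ be the supremum and infimum of $\tau$ on $\spt V$. By \eqref{eqn:touch} it suffices to show $\tau_+=\tau_-$.

\medskip
\textbf{Case 1: $d\geq2$.} Since $\tmax(R)\leq R$, there is a sequence $R_j\to\infty$ with $\tmax(2R_j)\leq4\tmax(R_j)$. Together with Lemma~\ref{lem:doubling}, this lets us apply Corollary~\ref{cor:out} at scale $R_j$ with both signs. We obtain points of $\spt V\cap B_{3R_j}\cap\{r\geq R_j/c\}$ at which $t\geq\tmax(R_j)/c$ and $t\leq c\,\tmin(R_j)$ respectively. By \eqref{eqn:farharnack}, $\tmax(R_j)\leq c\,\tmin(R_j)$. Hence $\tau_+$ and $\tau_-$ are finite.

Choose $p_j^\pm\in\spt V$ with $\tau(p_j^\pm)\to\tau_\pm$, and radii $\rho_j\geq j+|p_j^+|+|p_j^-|$. Lemma~\ref{lem:out} gives points $q_j^\pm\in\spt V$ with $\tau(q_j^\pm)\to\tau_\pm$ and $\rho_j/c\leq r(q_j^\pm)\leq|q_j^\pm|\leq2\rho_j$. Apply Lemma~\ref{lem:far} to $\rho_j^{-1}V$ and the points $q_j^-/\rho_j$. The limit $v$ satisfies
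\[
1\leq v\leq e^{(1-\gamma)(\tau_+-\tau_-)},
\]
and both bounds are attained on $\reg\bC$. By the strong maximum principle $v$ is constant, so $\tau_+=\tau_-$.

\medskip
\textbf{Case 2: $d<2$.} By Proposition~\ref{prop:bounded}, $\tau_+$ and $\tau_-$ are finite. For large $R$, let $p^+$ maximize $t^{1-\gamma}/W_0(\cdot/R)$ on $\spt V$, and let $p^-$ minimize $t\,W_0(\cdot/R)^P$. We have $W_0\geq\jb z^\sigma$, and $W_0(z/R)\to1$ for each fixed $z$ as $R\to\infty$. It follows that $\tau(p^\pm)\to\tau_\pm$ and $|p^\pm|=o(R)$. Lemma~\ref{lem:in} gives $r(p^\pm)\leq\Lambda t(p^\pm)$.

Let $\eta\in(0,1/4)$. For large $R$, Proposition~\ref{prop:measure} applies at both $p^+$ and $p^-$ with radius $R$. The two balls $B^l_R(y(p^\pm))$ almost coincide, so some $y$ satisfies $|\log\ell(y)-\tau(p^\pm)|\leq\eta$ for both signs. Letting $R\to\infty$ and then $\eta\to0$ gives $\tau_+=\tau_-$.
\end{proof}

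\section{Stable hypersurfaces}\label{sec:stable}

The remaining ingredient for Theorem~\ref{thm:stable} does not require one-sidedness. For $l=0$ it follows from the one-end theorem of \cite{CSZ}. See \cite[Section 3]{Wang} for a related multiplicity one result.

\begin{prop}\label{prop:mult}
Let $M\subset\R^{N+1}$ be a connected, smooth, properly embedded, stable minimal hypersurface, and suppose $R^{-1}M\to k[\bC]$ as $R\to\infty$. Then $k=1$.
\end{prop}

\begin{proof}
By the Schoen--Simon sheeting theorem \cite[Theorem 1]{SS}, the convergence is smooth away from the axis. So for each $\delta>0$, the part of $M$ in $\{r\geq\delta|z|\}$ consists, outside a large ball, of $k$ ordered graphs $M^1,\dots,M^k$ over $\bC$. Suppose $k\geq2$. Constants below may depend on $k$ but not on $\delta$. For a harmonic function $h$ on $M\cap B_s$, write
\[
D(s)=s^{2-N}\int_{M\cap B_s}|\nabla h|^2 .
\]

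\medskip
\textbf{Step 1.} We show that there are $\theta\in(0,1/4]$ and $s_*$, independent of $h$, such that
\begin{equation}\label{eqn:decay}
D(\theta s)\leq D(s)/4\qquad\text{for }s\geq s_* .
\end{equation}
By the Bochner formula and the refined Kato inequality, $u=|\nabla h|$ weakly satisfies
\[
u\Delta u\geq(N-1)^{-1}|\nabla u|^2-|A_M|^2u^2 .
\]
Testing the stability inequality with $u\zeta$ gives $\int\zeta^2|\nabla u|^2\leq(N-1)\int u^2|\nabla\zeta|^2$. The Michael--Simon inequality \cite{MS} then yields
\begin{equation}\label{eqn:reverse}
\|u\|_{L^{2N/(N-2)}(M\cap B_{s/2})}\leq c\,s^{-1}\|u\|_{L^2(M\cap B_s)} .
\end{equation}

Next consider a harmonic function of finite energy on $B_1\cap\reg\bC$. Since $n\geq3$, the axis has zero capacity, so the function is weakly harmonic across it. The link of $\bC$ is the spherical join of the connected manifold $\Sigma$ with $S^{l-1}$. Its Laplacian has discrete spectrum, and $0$ is a simple eigenvalue. Separating variables, we find $\alpha>0$ such that the scaled energy of any such function in $B_\theta$ is at most $\theta^{2\alpha}$ times its energy in $B_1$. Fix $\theta\leq1/4$ with $\theta^{2\alpha}<1/4$.

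Suppose \eqref{eqn:decay} fails for harmonic functions $h_j$ at scales $s_j\to\infty$. Rescale so that $s_j=1$ and $D(1)=1$. On each sheet, after subtracting constants, a subsequence converges smoothly to a harmonic function on $B_1\cap\reg\bC$. The energies of these $k$ limits sum to at most $1$. By \eqref{eqn:reverse} and H\"older's inequality, no energy concentrates on the axis in $B_{1/2}$. So $\lim_jD(\theta)\leq\theta^{2\alpha}<1/4$, which is a contradiction.

\medskip
\textbf{Step 2.} Fix $z_0\in\bC_0\times\{0\}$ with $|z_0|=1/2$. Let $h^i(s)$ be the mean of $h$ over $M^i\cap B_{s/4}(sz_0)$. After enlarging $s_*$, the Poincar\'e inequality on the sheets gives
\begin{equation}\label{eqn:means}
|h^i(s)-h^i(\theta s)|\leq c\,D(s)^{1/2}\qquad\text{for }s\geq s_* .
\end{equation}

Let $\delta<1/8$, and let $R=\theta^{-j}s_*$ with $j$ large depending on $\delta$. Define $g$ on $M\cap B_R$ to be $\chi(r/(\delta R))$ on $M^1$ and zero elsewhere, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $\int|\nabla g|^2\leq c\,\delta^{n-2}R^{N-2}$. Let $h$ minimize the energy in $g+W_0^{1,2}(M\cap B_R)$. The identity $\Delta_M|z|^2=2N$ gives a Poincar\'e inequality on $W^{1,2}_0(M\cap B_R)$ with constant $cR^2$, so
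\[
D(R)+R^{-N}\int_{M\cap B_R}|h-g|^2\leq c\,\delta^{n-2}.
\]
Hence $h^1(R)-h^2(R)\geq1-c\,\delta^{(n-2)/2}$. Summing \eqref{eqn:means} over the scales $R,\theta R,\dots$ with the help of \eqref{eqn:decay}, we get
\[
h^1(s_*)-h^2(s_*)\geq1-c\,\delta^{(n-2)/2}\geq1/2 ,
\]
once $\delta$ is fixed small.

On the other hand, since $M$ is connected, it has a compact connected smooth subdomain containing the two sets over which $h^1(s_*)$ and $h^2(s_*)$ are averaged. By \eqref{eqn:decay}, the energy of $h$ on this fixed domain is $O(4^{-j})$. So $h^1(s_*)-h^2(s_*)\to0$ as $j\to\infty$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Each component of $M$ has density at least $1$ at infinity, so there are finitely many. By Lemma~\ref{lem:blowdown} and Proposition~\ref{prop:mult}, each has density exactly $\theta_\bC(0)$ at infinity. A component is smooth and so differs from $\bC$. By Theorem~\ref{thm:main}, $\bC_0$ is minimizing in $\overline{E_0}$ and each component is a leaf $T_\lambda$.
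\end{proof}

\begin{thebibliography}{99}

\bibitem{CSZ} H.-D. Cao, Y. Shen and S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. 4 (1997), 637--644.

\bibitem{CC} M. P. Cavalcante and W. O. Costa-Filho, \emph{The halfspace theorem for minimal hypersurfaces in regions bounded by minimal cones}, arXiv:1810.03578.

\bibitem{ES} N. Edelen and G. Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, arXiv:2301.05967.

\bibitem{HS85} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem{Ilmanen} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem{Lin} F.-H. Lin, \emph{Approximation by smooth embedded hypersurfaces with positive mean curvature}, Bull. Austral. Math. Soc. 36 (1987), 197--208.

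\bibitem{Liu} Z. Liu, \emph{Stationary one-sided area-minimizing hypersurfaces with isolated singularities}, arXiv:1904.02289.

\bibitem{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{Moser} J. Moser, \emph{A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations}, Comm. Pure Appl. Math. 13 (1960), 457--468.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. 51 (1976), 333--341.

\bibitem{SimonGMT} L. Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

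\bibitem{SimonLiouville} L. Simon, \emph{A Liouville-type theorem for stable minimal hypersurfaces}, Ars Inven. Anal. (2021), Paper No. 5.

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem{Sz21} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem{Wang20} Z. Wang, \emph{Deformations of singular minimal hypersurfaces I, isolated singularities}, arXiv:2011.00548.

\bibitem{Wang} Z. Wang, \emph{Mean convex smoothing of mean convex cones}, arXiv:2202.07851.

\bibitem{White} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010), 421--432.

\end{thebibliography}

\end{document}
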